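\documentclass[10pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[Self-repelling fractional polymers]{The sharp existence threshold for self-repelling fractional polymers}
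\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the self-repelling polymer with Dirac interaction exists in $\R^d$, if it is driven by a fractional Brownian motion with Hurst parameter $H<1/2$ and started from its stationary Gaussian force profile. For $Hd<1$, the mollified equations converge to a limit that is independent of the mollifier, solves the singular equation, and has a regular local time. For $Hd\geq 1$, no subsequence is tight. In the plane, the construction covers the whole subcritical range. For Riesz potentials $|x|^{-\gamma}$, the threshold is $H\gamma=1$. The proofs rest on a new energy estimate: fractional noise regularises a measure preserving flow by up to $1/(2H)$ derivatives, with a constant that does not depend on the drift. As a second application, we construct solutions of stochastic equations with divergence-free drift of any regularity above $-1/(2H)$.
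\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

\subsection{General overview}

A self-repelling polymer is a random path that is pushed down the gradient of its own occupation measure. The model goes back to \cite{APP,NRW,DR}, and in $\R^d$ it reads
\begin{align}\label{eq: polymer}
 X_t = Z_t - \int_0^t \Big( \eta(X_r) + \int_0^r \nabla V(X_r - X_u)\,\dd u \Big)\,\dd r .
\end{align}
Here $Z$ is the noise, $V$ the interaction potential, and $\eta$ the initial force profile. Excluded volume corresponds to $V=\beta\delta_0$ with $\beta>0$. The inner integral is then $\beta\nabla L_r(X_r)$, the gradient of the local time evaluated at the tip of the path. The basic question is how rough $Z$ has to be for such an equation to have a meaning.

Friesen \cite{F} approached this question through the regularity of self-intersection measures and two-parameter nonlinear Young integration. For $\eta=0$ and a fractional Brownian motion $Z=B^H$, he obtained path-by-path well-posedness when $H<\frac{1}{d+4}$ for the Dirac potential, and when $H<\frac{1}{4+\gamma}$ for truncated Riesz potentials $|x|^{-\gamma}$. In that work, the double integral runs over the square $[0,t]^2$. For an odd kernel such as $\nabla V$, the two halves of the square cancel. The repulsion in \eqref{eq: polymer}, which lives on the half $u<r$, is therefore not captured.

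For \eqref{eq: polymer} itself, Giles and Gr\"afner \cite{GG} constructed the Dirac polymer in dimension $d=1$ with Brownian noise. Following the work on smooth potentials in \cite{TTV,HTV,TV}, they take for $\eta$ the Gaussian gradient field that makes the profile seen from the tip stationary in time. In dimension $d=2$, the Brownian model is critical: the mollified polymer is superdiffusive \cite{TV}, and the limit theorem in \cite{CG} requires a coupling constant that vanishes with the mollification. To our knowledge, no construction with fixed $\beta>0$ was available in any dimension $d\geq2$.

\subsection{Polymers with distributional self-interaction}

We work in the same stationary setting, with $Z=B^H$ and $H\in(0,1/2)$. Our main results, Theorems \ref{thm: convergence} and \ref{thm: divergence}, show that for $V=\beta\delta_0$
\begin{align}\label{eq: threshold}
 \text{the mollified versions of \eqref{eq: polymer} converge} \quad\Longleftrightarrow\quad Hd<1 .
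\end{align}
Thus the polymer exists precisely when the noise has a square integrable local time, see \cite{GH}. The convergence holds conditionally on $\eta$, and the limit does not depend on the mollifier. It solves \eqref{eq: polymer}, and its local time has every Sobolev regularity below $\frac{1}{2H}-\frac d2$, as does the local time of $B^H$. For $Hd\geq1$, including the borderline case, the approximations are not tight along any sequence. For $V(x)=|x|^{-\gamma}$ with $0<\gamma<d$, the same statements on convergence and tightness hold with $Hd$ replaced by $H\gamma$.

In dimensions one and two, \eqref{eq: threshold} covers all $H<1/2$. In the plane, this is the entire range $H<\frac{2}{d+2}$ in which the equation is subcritical under scaling. It lies beyond the general theory of fractional equations even if the self-interaction is switched off. Indeed, $\eta$ has regularity just below $-d/2$, so the strong theory of \cite{CaGu} requires $H<\frac1{d+2}$, and the weak theory of \cite{BM} requires $H<\frac{1}{d+1}$.

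We do not treat the profile $\eta=0$, which is also excluded in \cite{GG}, nor the case $H\geq1/2$. The solution is characterised as the common limit of the approximations. We make no claim about pathwise uniqueness.

\subsection{An energy estimate for fractional noise}

For Brownian noise, equations with an explicit invariant measure can be solved far beyond the Young regime by the method of energy solutions \cite{GJ,GuP,GrP,GG}. That method starts from the Dirichlet form of a Markov process, which is not available for $B^H$. Theorem \ref{thm: energy} provides a substitute. It states that conditional expectations along a measure preserving flow driven by $B^H$ are square integrable in time with values in the Sobolev space of any order $s<\frac1{2H}$. The drift does not enter the constant.

The reason is as follows. For $H<1/2$, a jump of the noise at time $t$ is produced by adding the drift $c\,(a-t)^{-H-1/2}$ to the underlying Brownian motion. This drift is not square integrable, but it is integrable. Spatial derivatives at time $t$ are therefore fractional integrals of martingale representation kernels, and those are bounded by a variance. Inverting the fractional kernel in this way is familiar from Girsanov arguments \cite{NO}. We combine the estimate with the Gaussian invariance, time reversal and Fock space representation of \cite{TTV,HTV}, and with a commutator bound for the number operator in the spirit of \cite{GuP,GG}.

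The estimate also applies to $\dd X_t=b(X_t)\,\dd t+\dd B^H_t$. For divergence-free $b\in\mathcal C^{-\alpha}$, Theorem \ref{thm: divfree} gives convergence of the mollified equations, in measure with respect to the starting point, whenever $\alpha<\frac1{2H}$. For general drifts, weak uniqueness is proved in \cite{BM} for $\alpha<\frac{1}{2H}-\frac12$. The Brownian counterpart of our result can be found in \cite{GrP}.

\subsection{Structure of the work}

Section 2 collects the properties of the noise that we use. The energy estimate is proved in Section 3. Section 4 contains the statements and proofs for the polymer, followed by examples. Divergence-free drifts are treated in Section 5.

\section{Preliminaries}

\subsection{Notation}

Throughout, $H\in(0,1/2)$ and $\jb{k}=(1+|k|^2)^{1/2}$. Inner products $(\cdot,\cdot)$ are antilinear in the first argument. A \emph{mollifier} is an even Schwartz function $\rho\geq0$ with integral one. We write $\rho_\e=\e^{-d}\rho(\cdot/\e)$ for $\e\in(0,1]$, and note that $|\widehat\rho|\leq\widehat\rho(0)=1$. Step functions are $\R^d$-valued, right-continuous, and have finitely many steps and bounded support.

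The next lemma turns estimates on characteristic functionals into convergence of conditional laws.

\begin{Lemma}\label{lemma: criterion}
Let $\omega$ be a random variable, and let $(Y^\e,Z)$ be a tight family of continuous processes started at zero. Suppose that $\E[\exp(\ii\int\xi\cdot\dd Y^\e+\ii\int\vartheta\cdot\dd Z)\,|\,\omega]$ is Cauchy in $L^2$ as $\e\to0$, for all step functions $\xi,\vartheta$. Then the conditional laws of $(Y^\e,Z)$ given $\omega$ converge weakly, in probability.
\end{Lemma}
\begin{proof}
By tightness and Markov's inequality, for each $\delta>0$ there is a compact set of probability measures that contains each of the conditional laws with probability at least $1-\delta$. The characteristic functionals with rational data form a countable family of continuous functions that separates points. They therefore generate the uniform structure of this compact set, and the conditional laws are Cauchy in probability.
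\end{proof}

\subsection{The noise}\label{sec: noise}

We allow for noises of the form $Z=B^H+\psi$. Here $B^H$ is a standard fractional Brownian motion in $\R^d$, and $\psi$ is an arbitrary deterministic continuous path with $\psi_0=0$. None of our constants depends on $\psi$. This class is stable under the shifts $Z_{t+\cdot}-Z_t$ and under time reversal.

Let $K(v)=c_Hv^{H-1/2}\1_{\{v>0\}}$. Adding a causal and an anticausal Mandelbrot--Van Ness representation \cite{MVN}, we may assume that
\[
 B^H_t=\int_\R\big(K(t-a)-K(-a)\big)\,\dd W^+_a+\int_\R\big(K(a-t)-K(a)\big)\,\dd W^-_a
\]
with independent two-sided Brownian motions $W^\pm$ in $\R^d$. Let $\cS_t$ be generated by the increments of $W^+$ before time $t$ and those of $W^-$ after time $t$. Let $\F_t$ be generated by $\cS_t$ and all of $W^-$. The following properties can be read off from the representation.

\begin{enumerate}
\item[(N1)] We have $Z_t=\int_0^tK(t-a)\,\dd W^+_a+\psi^+_t$ for a continuous $\F_0$-measurable path $\psi^+$. For functionals of the increments of $Z$ after time $t$, the conditional expectations given $\F_t$ and given $\cS_t$ agree. The same holds after time reversal, with $W^+$ and $W^-$ exchanged.
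\item[(N2)] Given $\cS_t$, the increments of $Z$ before time $t$ are independent of those after time $t$.
\item[(N3)] For $r\leq t$ we have $|\E[\ee^{\ii k\cdot(Z_t-Z_r)}\,|\,\cS_t]|\leq\exp(-c|k|^2(t-r)^{2H})$.
\end{enumerate}

\subsection{Iterated integrals}

Let $W$ be a scalar Brownian motion, and let $(\F_t)_{t\in[0,T]}$ be generated by $W$ and an independent $\sigma$-field $\F_0$. Write $\E_t=\E[\,\cdot\,|\F_t]$. For a square integrable $\F_T$-measurable $\Phi$ with values in a Hilbert space, set $\Gamma_0=\Phi$ and apply the martingale representation theorem repeatedly:
\[
 \Gamma_{n-1}(a_2,\dots,a_n)=\E_0\Gamma_{n-1}(a_2,\dots,a_n)+\int_0^{a_2}\Gamma_n(a_1,\dots,a_n)\,\dd W_{a_1}.
\]
The upper limit is $T$ when $n=1$. We extend $\Gamma_n$ by zero outside $\{0<a_1<\dots<a_n<T\}$. Denote by $J_n(\theta)$ the iterated It\^o integral of a deterministic square integrable kernel $\theta$ supported in $\{t<a_1<\dots<a_n<T\}$. Applying the It\^o isometry $n$ times, we obtain
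\begin{align}\label{eq: iterated}
 \|\Gamma_n\|^2:=\int\E\|\Gamma_n(a)\|^2\,\dd a\leq\E\|\Phi\|^2,\qquad
 \E_t[\Phi J_n(\theta)]=\int\theta(a)\,\E_t\Gamma_n(a)\,\dd a .
\end{align}

Next, let $G$ be a functional of the path $\int_0^\cdot K(\cdot-a)\,\dd W_a+\psi^+$ that is smooth and bounded together with its derivatives. Let $h_0,h_1\in L^2(t,T)$, with $h_0$ supported to the left of $h_1$. Differentiating the Cameron--Martin formula gives
\begin{align}\label{eq: CM}
 \E_t\big[\partial_{K\ast h_1}^nG\big]=n!\,\E_t\big[GJ_n(h_1^{\otimes n})\big],\qquad
 \E_t\big[\partial_{K\ast h_0}\partial_{K\ast h_1}^{n-1}G\big]=(n-1)!\,\E_t\big[GJ_n(h_0\otimes h_1^{\otimes(n-1)})\big],
\end{align}
where $\partial_e$ denotes the derivative in the direction of the path $e$.

\section{Regularisation of measure preserving flows}

\subsection{The energy estimate}

Let $\cH$ be a separable complex Hilbert space, and let $P=(P^1,\dots,P^d)$ be commuting self-adjoint operators on $\cH$. In applications, $\ee^{\ii y\cdot P}$ is the translation by $y$. Fix $T>0$ and a step function $\vartheta$, and put $P_t=P+\vartheta_t$. For $t\in[0,T)$, let $F_t$ be an $\cH$-valued map on the Banach space of bounded Borel functions $w:(t,T]\longrightarrow\R^d$. We assume that $\Phi_t:=F_t(Z-Z_t)$ is jointly measurable, and impose the following conditions.

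\begin{enumerate}
\item[(A1)] $F_t$ is infinitely Fr\'echet differentiable, and it is bounded together with each of its derivatives. Moreover, $\partial_{e_1}\cdots\partial_{e_n}F_t(w)$ is continuous in $e_1$ under bounded pointwise convergence.
\item[(A2)] $F_t(w+y)=\ee^{\ii y\cdot P_t}F_t(w)$ for all constants $y\in\R^d$.
\item[(A3)] $\Phi_0=R_t+\cU_t\Phi_t$, where $R_t$ is a square integrable $\F_t$-measurable vector and $\cU_t$ is an $\F_t$-measurable linear isometry of $\cH$.
\end{enumerate}

Condition (A1) is qualitative, and the size of the derivatives plays no role below. Condition (A2) says that a jump of the noise translates the state. Condition (A3) is where the preservation of a measure enters.

\begin{Theorem}\label{thm: energy}
Suppose that (A1) -- (A3) hold. Let $u_t=\E[\Phi_t\,|\,\F_t]$ and $M^2=\E\|\Phi_0\|^2$, and define
\[
 \beta_j=2^{\frac{j}{2H}}\Big(\int_0^T\E\big\|\1_{\{|P_t|\geq2^j\}}u_t\big\|^2\,\dd t\Big)^{1/2},\qquad j\geq0 .
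\]
There are a constant $C$ and a sequence $\delta_J\to0$, both depending only on $d$ and $H$, such that
\begin{align}\label{eq: shells}
 \sup_{j\geq0}\beta_j\leq CM\qquad\text{and}\qquad\frac1J\sum_{j<J}\beta_j\leq\delta_JM .
\end{align}
In particular, for $0<s<\frac1{2H}$,
\begin{align}\label{eq: energy}
 \int_0^T\E\|\jb{P_t}^su_t\|^2\,\dd t\leq C_{d,H,s}(1+T)\sup_{t<T}\E\|\Phi_t\|^2 .
\end{align}
\end{Theorem}
\begin{proof}
If $|p|\geq2^j$, then some coordinate of $p$ has modulus at least $\Lambda=2^j/\sqrt d$. It thus suffices to treat one coordinate, which we again denote by $P_t$, with the threshold $\Lambda$. By Jensen's inequality, we may add the other coordinates of $W^+$ to $\F_0$. We are then in the setting of \eqref{eq: iterated} and \eqref{eq: CM}, and all directions below point along the chosen coordinate.

\textit{Step 1.} Since $H<1/2$, the function $h(v)=c\,v^{-H-1/2}$ is locally integrable on $[0,\infty)$, and for a suitable $c>0$ it satisfies $K\ast h\equiv1$ on $(0,\infty)$. For $r>0$, let $h_-=h\1_{(0,r]}$ and $h_+=h\1_{(r,\infty)}$. Denote by $\partial_\pm$ the derivative in the direction $(K\ast h_\pm)(\cdot-t)$. Both directions take values in $[0,1]$, and their sum is the constant one. Hence (A2) shows that $\ii P_tG=\partial_-G+\partial_+G$, where $G$ is $F_t$ or any of its directional derivatives. Fix an integer $n_0$ with $n_0H>1/2$, so that $n_0\geq2$. By induction,
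\[
 (\ii P_t)^{n_0}F_t=\partial_+^{n_0}F_t+\sum_{n=1}^{n_0}(\ii P_t)^{n_0-n}\,\partial_-\partial_+^{n-1}F_t .
\]
We apply the bounded operator $(\ii P_t)^{-n_0}\1_{\{|P_t|\geq\Lambda\}}$, evaluate at $Z-Z_t$, and take conditional expectations. This gives
\begin{align}\label{eq: expansion}
 \big\|\1_{\{|P_t|\geq\Lambda\}}u_t\big\|\leq\Lambda^{-n_0}\big\|\E_t[\partial_+^{n_0}F_t]\big\|+\sum_{n=1}^{n_0}\Lambda^{-n}\big\|\E_t[\partial_-\partial_+^{n-1}F_t]\big\| .
\end{align}

\textit{Step 2.} Each conditional expectation on the right-hand side of \eqref{eq: expansion} has an order $n$, the number of derivatives. We attach to it the kernel $\theta_r=h_+^{\otimes n}$ or $\theta_r=h_-\otimes h_+^{\otimes(n-1)}$, respectively, on $\{0<v_1<\dots<v_n\}$. Let $\Gamma_n$ be the representation kernels of $\Phi_0$. For a kernel $\theta$, put
\[
 N(\theta)=\int\Big(\int\theta(v)^2\,\dd v_2\cdots\dd v_n\Big)^{1/2}\dd v_1,\qquad
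 S(\theta)^2=\int_0^T\E\Big\|\int\theta(v)\,\E_t\Gamma_n(t+v_1,\dots,t+v_n)\,\dd v\Big\|^2\dd t .
\]
Minkowski's inequality in $v_1$, the Cauchy--Schwarz inequality in $v_2,\dots,v_n$, and Jensen's inequality yield
\begin{align}\label{eq: SN}
 S(\theta)\leq N(\theta)\|\Gamma_n\|\leq N(\theta)M .
\end{align}
By scaling, $N(\theta_r)=r^{\frac12-nH}N(\theta_1)$. Here $N(\theta_1)$ is finite. For the kernels containing $h_-$, this holds because $h_-\in L^1$ and $h_+\in L^2$. For $h_+^{\otimes n_0}$, it holds because $\int_1^\infty v^{-\frac12-n_0H}\,\dd v<\infty$.

We claim that each of the conditional expectations has norm at most $n!\,S(\theta_r)$ in $L^2(\dd t\otimes\mathbb P;\cH)$. First replace $h_-$ by the square integrable function $h\1_{(r',r]}$. By \eqref{eq: CM}, the conditional expectation equals $n!$ or $(n-1)!$ times $\E_t[\Phi_tJ_n]$, where $J_n$ is the iterated integral of the kernel shifted by $t$. Since $\E_tJ_n=0$, condition (A3) gives
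\[
 \|\E_t[\Phi_tJ_n]\|=\|\E_t[\Phi_0J_n]\|,
\]
and the right-hand side is computed by \eqref{eq: iterated}. Now let $r'\to0$. The directions $K\ast(h\1_{(r',r]})$ increase to $K\ast h_-$, so the derivatives converge by (A1). The kernels converge in the norm $N$. The claim follows from \eqref{eq: SN} and Fatou's lemma.

\textit{Step 3.} Let $\lambda\in(0,1]$ and choose $r=r_j=(\lambda/\Lambda)^{1/H}$. By the previous steps,
\begin{align}\label{eq: terms}
 \Lambda^{\frac1{2H}}\Big(\int_0^T\E\big\|\1_{\{|P_t|\geq\Lambda\}}u_t\big\|^2\dd t\Big)^{1/2}\lesssim\sum\lambda^{\frac1{2H}-n}\,r^{nH-\frac12}S(\theta_r),
\end{align}
where the sum runs over the $n_0+1$ terms of \eqref{eq: expansion}. For $\lambda=1$, \eqref{eq: SN} gives the first bound in \eqref{eq: shells}. Summation over dyadic shells then proves \eqref{eq: energy}.

For the second bound, note that the term of order $n=1$ contributes at most $C\lambda^{\frac1{2H}-1}M$. For a term of order $n\geq2$ and $L>1$, split its kernel according to whether $v_n-v_1$ lies in $[r/L,Lr]$. The argument for \eqref{eq: SN} gives
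\[
 r^{nH-\frac12}S(\theta_r)\leq N\big(\theta_1\1_{\{v_n-v_1\notin[1/L,L]\}}\big)M+N(\theta_1)\big\|\Gamma_n\1_{\{r/L\leq a_n-a_1\leq Lr\}}\big\| .
\]
The first factor on the right tends to zero as $L\to\infty$, by dominated convergence. Each value of $a_n-a_1$ lies in at most $C(1+\log L)$ of the intervals $[r_j/L,Lr_j]$. Hence the squares of the last norm, summed over $j$, are bounded by $C(1+\log L)M^2$. The average of \eqref{eq: terms} over $j<J$ is therefore at most
\[
 C\lambda^{\frac1{2H}-1}M+C_\lambda\Big(o_L(1)+\sqrt{(1+\log L)/J}\Big)M .
\]
Choosing first $\lambda$ small, then $L$ large, and finally $J$ large completes the proof.
\end{proof}

\subsection{Additive functionals}

The following consequence replaces the It\^o trick of \cite{GJ}.

\begin{Corollary}\label{cor: additive}
Let $T\leq1$ and let $\vartheta$ be constant on $[0,T]$. Let $\cU_{t,r}$ be unitary operators that depend only on the increments of $Z$ on $[t,r]$ and satisfy $\cU_{t,r}\cU_{r,r'}=\cU_{t,r'}$. Let $f\in\cH$, and suppose that $\Phi_t=\int_t^T\cU_{t,r}f\,\dd r$ is given by maps $F_t$ that satisfy (A1) and (A2). Then
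\[
 \E\|\Phi_0\|^2\leq C_{d,H,s}\,T\,\|\jb{P+\vartheta}^{-s}f\|^2,\qquad 0<s<\tfrac1{2H}.
\]
\end{Corollary}
\begin{proof}
Condition (A3) holds with $\cU_t=\cU_{0,t}$. By unitarity, $\|\Phi_t\|^2=2\,\mathrm{Re}\int_t^T(f,\Phi_r)\,\dd r$. Let $Q=\sup_t\E\|\Phi_t\|^2\leq\|f\|^2$. Using \eqref{eq: energy}, we find
\[
 Q\leq2\|\jb{P+\vartheta}^{-s}f\|\int_0^T\|\jb{P+\vartheta}^s\,\E u_r\|\,\dd r\lesssim\|\jb{P+\vartheta}^{-s}f\|\sqrt{TQ},
\]
which proves the assertion.
\end{proof}

\section{Self-repelling polymers}

\subsection{Main results}

Let $m$ be a symmetric nonnegative Borel measure on $\R^d$ with $m(\{0\})=0$. We consider the following conditions for an exponent $\gamma\geq0$.

\begin{enumerate}
\item[(B1)] There is $C_m>0$ with $m(\{k:|k-p|\leq R\})\leq C_mR^\gamma$ for all $p\in\R^d$ and $R\geq1$.
\item[(B2)] There is $c_m>0$ with $m(\{k:|k|\leq R\})\geq c_mR^\gamma$ for all large $R$.
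\end{enumerate}

The potential is the tempered distribution $V(x)=\int\ee^{\ii k\cdot x}m(\dd k)$. The initial profile $\eta$ is the centred Gaussian distribution-valued field, independent of $Z$, with covariance
\[
 \E[\eta(x)\otimes\eta(y)]=\int\ee^{\ii k\cdot(x-y)}\,\frac{k\otimes k}{|k|^2}\,m(\dd k).
\]
For a mollifier $\rho$, set $\eta^\e=\rho_\e\ast\eta$ and $V^\e=\rho_\e\ast\rho_\e\ast V$. Almost surely, $\eta^\e$ is smooth and has at most linear growth, while $V^\e$ has bounded derivatives. Hence \eqref{eq: polymer} with data $(\eta^\e,V^\e)$ has a unique global solution $X^\e$.

\begin{Theorem}\label{thm: convergence}
Let $H<1/2$, and suppose that (B1) holds with $H\gamma<1$. There is an $\eta$-measurable probability measure $Q_\eta$ on $C(\R_+;\R^d)^2$ such that, for every mollifier, the conditional law of $(X^\e,Z)$ given $\eta$ converges weakly to $Q_\eta$ in probability. If $(X,Z)$ has conditional law $Q_\eta$ given $\eta$, then the following assertions hold.
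\begin{enumerate}
\item[(a)] $Z$ has its original law and is independent of $\eta$. For each $t$, the path $X|_{[0,t]}$ is conditionally independent of $Z$ given $\eta$ and $Z|_{[0,t]}$.
\item[(b)] For every mollifier $\varrho$ and $t\geq0$, with the limit taken in $L^2$,
\[
 X_t=Z_t-\lim_{\delta\to0}\int_0^t\Big((\varrho_\delta\ast\eta)(X_r)+\int_0^r\nabla(\varrho_\delta\ast V)(X_r-X_u)\,\dd u\Big)\dd r .
\]
\item[(c)] For $0<s<\frac1{2H}$ and $0\leq t_2-t_1\leq1$,
\begin{align}\label{eq: occupation}
 \E\Big|\int_{t_1}^{t_2}\ee^{\ii k\cdot X_r}\,\dd r\Big|^2\leq C_{d,H,s}(t_2-t_1)\jb{k}^{-2s},\qquad k\in\R^d .
\end{align}
In particular, the occupation measure of $X$ on a bounded interval belongs a.s.\ to the $L^2$-Sobolev space of every order below $\frac1{2H}-\frac d2$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm: divergence}
Let $H<1/2$ and $Z=B^H$, and suppose that (B1) and (B2) hold with $H\gamma\geq1$. Then, for any mollifier, there is no sequence $\e_n\to0$ such that $(X_t^{\e_n})_{n\geq1}$ is tight for almost every $t\in[0,1]$.
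\end{Theorem}

\subsection{Finitely many modes}\label{sec: modes}

We prove all estimates for finitely supported $m$, with constants that depend on $m$ only through (B1). They carry over to general $m$ as follows. Divide $\R^d$ into the cubes of the grid $N^{-1}\mathbb Z^d$. Move the mass of each cube contained in $\{|k|\leq N\}$ to its centre, discard the remaining mass, and symmetrise. For $N\geq d$, the resulting measure $m_N$ satisfies (B1) with the constant $2^\gamma C_m$. Moreover, $\int f\,\dd m_N\to\int f\,\dd m$ for bounded, rapidly decreasing $f$ that are continuous away from zero. Thus any finite collection of mollifications of $\eta$ converges jointly in law in $C^2_{\mathrm{loc}}$, and the mollified potentials converge in $C^2_{\mathrm{loc}}$. By Gronwall's lemma, the solution of \eqref{eq: polymer} is continuous under this convergence. Hence expectations of bounded continuous functionals converge, and upper bounds on moments are preserved by Fatou's lemma.

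So let $m$ be supported on a finite set $\K$, with masses $m_k$. Let $\sigma$ be a real even multiplier with $|\sigma|\leq1$, for example $\sigma(k)=\widehat\rho(\e k)$. Let $\zeta=(\zeta_k)_{k\in\K}$ be standard complex Gaussian variables, independent apart from the relation $\zeta_{-k}=\overline{\zeta_k}$. Define
\[
 g(k)=\ii\,\sigma(k)\sqrt{m_k}\,\frac{k}{|k|},\qquad c_k=\sigma(k)\sqrt{m_k}\,|k|=\ii k\cdot\overline{g(k)} .
\]
The mollified profile is $\sum_kg(k)\zeta_k\ee^{\ii k\cdot x}$, and the gradient of the mollified potential is $\sum_kg(k)c_k\ee^{\ii k\cdot x}$. For a driving path $z$, we write $X=z+Y$ and
\begin{align}\label{eq: modes}
 \zeta_k(t)=\ee^{\ii k\cdot X_t}\Big(\zeta_k+c_k\int_0^t\ee^{-\ii k\cdot X_r}\dd r\Big).
\end{align}
These are the coordinates of the profile seen from the tip. Equation \eqref{eq: polymer} becomes $\dot Y_t=-\sum_kg(k)\zeta_k(t)$. If $z$ is $C^1$, then
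\begin{align}\label{eq: ODE}
 \dot\zeta_k=\ii k\cdot\Big(\dot z-\sum_lg(l)\zeta_l\Big)\zeta_k+c_k .
\end{align}

Let $\cH$ be the $L^2$-space of the law of $\zeta$. We use its chaos decomposition, see \cite{J}. The operator $a_k=\partial/\partial\zeta_k$ has the adjoint $a_k^*=\zeta_k-a_{-k}$. Put
\[
 \cN=\sum_ka_k^*a_k,\qquad P=\sum_kk\,a_k^*a_k,\qquad a(g)=\sum_k\overline{g(k)}\,a_k,\qquad a^*(g)=\sum_kg(k)\,a_k^*,
\]
and $\|f\|_s=\|\jb P^sf\|$. The group $\ee^{\ii y\cdot P}$ acts through the translation $\zeta_k\mapsto\ee^{\ii k\cdot y}\zeta_k$. The $n$-th chaos $\{\cN=n\}$ is a finite-dimensional space of polynomials, which we identify with the symmetric functions on $\K^n$. On it, $P$ is multiplication by $p=k_1+\dots+k_n$. For $f$ in the $(n+1)$-th chaos,
\begin{align}\label{eq: annihilation}
 (a(g)f)(k_1,\dots,k_n)=\sqrt{n+1}\sum_k\overline{g(k)}\,f(k,k_1,\dots,k_n).
\end{align}

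Given step functions $\xi,\vartheta$, we start the system at time $t$ from $\zeta$ and define
\[
 (\cU_{t,r}f)(\zeta)=\exp\Big(\ii\int_t^r\xi\cdot\dd Y+\ii\int_t^r\vartheta\cdot\dd z\Big)f(\zeta(r)),\qquad
 A_t=a^*(g)\cdot(P+\xi_t)+(P+\xi_t)\cdot a(g).
\]
Then $\cU_{t,r}\cU_{r,r'}=\cU_{t,r'}$, and $A_t$ is symmetric on polynomials. Part (a) of the next lemma, and the time reversal used in part (c), are path-by-path versions of observations in \cite{TTV,HTV}.

\begin{Lemma}\label{lemma: flow}
\begin{enumerate}
\item[(a)] For every continuous $z$, the operators $\cU_{t,r}$ are unitary. Let $z$ be $C^1$, let $w_t$ be a piecewise $C^1$ path of polynomials of bounded degree, and let $\Theta_t=\cU_{0,t}^{-1}\Theta_0$ with $\Theta_0\in\cH$. Then
\begin{align}\label{eq: weak}
 \frac{\dd}{\dd t}(w_t,\Theta_t)=(\dot w_t+\cG_tw_t,\Theta_t),\qquad \cG_t=\ii\big(\dot z_t\cdot(P+\vartheta_t)-A_t\big).
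\end{align}
\item[(b)] For $z=Z$ and a polynomial $f$, both $\cU_{t,T}f$ and $\int_t^T\cU_{t,r}f\,\dd r$ satisfy (A1) -- (A3).
\item[(c)] For $z=Z$, a polynomial $f$ and $0<s<\frac{1}{2H}$,
\begin{align}\label{eq: two sided}
 \int_0^T\E\big\|\E[\cU_{t,T}f\,|\,\cS_t]\big\|_s^2\,\dd t+\int_0^T\E\big\|\E[\cU_{0,t}^{-1}f\,|\,\cS_t]\big\|_s^2\,\dd t\leq C\|f\|^2,
\end{align}
where $C$ depends only on $d,H,s,T$ and $\sup|\vartheta|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Let $z$ be $C^1$. We have $\sum_kk\,\zeta_ka_k=P$ and $\sum_kg(k)\zeta_k=a^*(g)+a(g)$. The relation $[P,a_k]=-ka_k$ gives $\sum_kc_ka_k=\ii(a(g)\cdot P-P\cdot a(g))$. By \eqref{eq: ODE} and the chain rule, $\frac{\dd}{\dd t}\cU_{0,t}w_t=\cU_{0,t}(\dot w_t+\cG_tw_t)$ with
\[
 \cG_t=\ii\dot z_t\cdot(P+\vartheta_t)-\ii\big(a^*(g)+a(g)\big)\cdot(P+\xi_t)+\ii\big(a(g)\cdot P-P\cdot a(g)\big),
\]
which is the operator in \eqref{eq: weak}. For $\xi=\vartheta=0$ we have $(1,\cG_tw)=0$ for all polynomials $w$. Thus the vector field in \eqref{eq: ODE} is divergence-free with respect to the Gaussian measure. By \eqref{eq: modes}, $|\zeta(t)|\leq|\zeta|+C|t|$, so its flow is global in both time directions. It preserves the Gaussian measure by Liouville's theorem. This proves unitarity and \eqref{eq: weak}. The flow and its inverse are continuous under uniform convergence of $z$, so unitarity extends to continuous paths.

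(b) Started at time $t$, the system formed by \eqref{eq: modes} and $\dot Y=-\sum_kg(k)\zeta_k(\cdot)$ makes sense with $X=w+Y$ for any bounded Borel $w$ on $(t,T]$. We evaluate the finite sum $\int\vartheta\cdot\dd w$ with the convention $w_t=0$. This defines $F_t$. The coefficients of the linearised system are bounded by $C(1+|\zeta|)$. By Gronwall's lemma, each derivative of $F_t(w)(\zeta)$ with respect to $w$ is bounded by $C\ee^{C|\zeta|}\in\cH$, uniformly in $w$. A direction enters these derivatives only through time integrals and through its values at finitely many times. This gives (A1). Adding a constant $y$ to $w$ translates the initial profile by $y$ and produces the factor $\ee^{\ii y\cdot\vartheta_t}$, which is (A2). Condition (A3) follows from part (a).

(c) The first term is bounded by \eqref{eq: energy} and (N1). For the second, inspection of \eqref{eq: ODE} shows that $r\mapsto(Y_{T-r}-Y_T,-\zeta(T-r))$ solves the same system with the driving path $z_{T-r}-z_T$. This extends to continuous $z$ by approximation. Let $\widetilde\cU$ be the propagator of this reversed path with the data $\xi(T-\cdot)$ and $\vartheta(T-\cdot)$, and let $(If)(\zeta)=f(-\zeta)$. Then $\cU_{0,t}^{-1}=I\,\widetilde\cU_{T-t,T}\,I$. Since $I$ is unitary and commutes with $P$, the bound follows from \eqref{eq: energy} and the reversed form of (N1).
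\end{proof}

\subsection{Convergence}

In this subsection $H\gamma<1$. We fix $\kappa\in(0,1]$ and $s$ such that
\begin{align}\label{eq: exponents}
 \max\{1,\gamma/2\}+\kappa<s<\frac1{2H},
\end{align}
and write $[\sigma]=\sup_k|\sigma(k)|\jb k^{-\kappa}$. The operator $A_t$ is linear in $\sigma$, and the next lemma does not require $|\sigma|\leq1$.

\begin{Lemma}\label{lemma: sector}
Let $f'$ belong to the $n$-th chaos and $f$ to the $(n+1)$-th chaos. Then
\[
 \big|\big(f',(P+\xi)\cdot a(g)f\big)\big|\leq C\jb\xi\,[\sigma]\sqrt{n+1}\,\|f'\|_s\|f\|_s,\qquad\xi\in\R^d .
\]
\end{Lemma}
\begin{proof}
By \eqref{eq: annihilation}, the Cauchy--Schwarz inequality and $\jb k\leq\sqrt2\jb p\jb{p+k}$,
\begin{align*}
 \|a(g)f\|_{-\kappa}^2&\leq(n+1)\|f\|_s^2\,\sup_p\Big(\jb p^{-2\kappa}\sum_k|g(k)|^2\jb{p+k}^{-2s}\Big)\\
 &\lesssim(n+1)[\sigma]^2\|f\|_s^2\,\sup_p\int\jb{p+k}^{-2(s-\kappa)}m(\dd k).
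\end{align*}
The last supremum is finite by (B1), since $2(s-\kappa)>\gamma$. Finally, $\|(P+\xi)f'\|_\kappa\lesssim\jb\xi\|f'\|_s$ because $1+\kappa<s$.
\end{proof}

The factor $\sqrt{n+1}$ prevents a direct comparison of two multipliers. We remove it by cutting off the chaos expansion.

\begin{Proposition}\label{prop: comparison}
Let $\sigma,\sigma'$ be two multipliers bounded by one, with propagators $\cU,\cU'$ driven by $Z$. Then
\[
 \big\|\E[\cU_{0,T}1]-\E[\cU'_{0,T}1]\big\|\leq C\,[\sigma-\sigma']^{1/2},
\]
where $\E$ averages over $Z$, and $C$ depends only on $d,H,\gamma,C_m,\kappa,s,T,\xi,\vartheta$.
\end{Proposition}
\begin{proof}
Let $f$ be a polynomial with $\|f\|=1$. Put $\Psi_t=\cU_{0,t}^{-1}f$ and $\Phi'_t=\cU'_{t,T}1$. For $n\geq1$, consider the finite rank operator $\chi=(1-\cN/n)_+$, which commutes with $P$ and fixes the constant $1$. For a $C^1$ driving path, \eqref{eq: weak} shows that $w_t=\chi\Phi'_t$ satisfies $\dot w_t=-\chi\cG'_t\Phi'_t$. We apply \eqref{eq: weak} once more, now to $w_t$ and $\Psi_t$. The terms containing $\dot z$ cancel, and we obtain
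\begin{align}\label{eq: duality}
 (f,\cU_{0,T}1)-(f,\chi\,\cU'_{0,T}1)=-\ii\int_0^T(\Psi_t,O_t\Phi'_t)\,\dd t,\qquad O_t=[A_t,\chi]+\chi(A_t-A'_t).
\end{align}
Since $O_t$ has finite rank, this identity extends to continuous driving paths.

The operator $O_t$ connects only the levels $j$ and $j+1$ with $j<n$. Between these levels, $\chi$ changes by $1/n$. Lemma \ref{lemma: sector} and the Cauchy--Schwarz inequality in $j$ therefore give
\[
 |(f_1,O_tf_2)|\lesssim\big(n^{-1/2}+[\sigma-\sigma']\,n^{1/2}\big)\|f_1\|_s\|f_2\|_s .
\]
The vector $\Psi_t$ depends on the increments of $Z$ before time $t$, and $\Phi'_t$ on those after time $t$. By (N2),
\[
 \E(\Psi_t,O_t\Phi'_t)=\E\big(\E[\Psi_t|\cS_t],\,O_t\,\E[\Phi'_t|\cS_t]\big).
\]
We take expectations in \eqref{eq: duality}, use \eqref{eq: two sided}, and optimise over $f$. This yields
\[
 \big\|\E[\cU_{0,T}1]-\chi\,\E[\cU'_{0,T}1]\big\|\lesssim n^{-1/2}+[\sigma-\sigma']\,n^{1/2}.
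\]
The same bound with both multipliers equal to $\sigma'$ reads $\|(1-\chi)\E[\cU'_{0,T}1]\|\lesssim n^{-1/2}$. Adding the two estimates and choosing $n=\lceil[\sigma-\sigma']^{-1}\rceil$ proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: convergence}]
\textit{Step 1.} We first derive bounds that are uniform in $\e$. Let $m$ be finitely supported and $\tau=t_2-t_1\in(0,1]$. By Lemma \ref{lemma: flow}.(a), $\zeta(t_1)$ has the law of $\zeta$ and is independent of $Z$, so we may restart the system at time $t_1$. Let $\mu$ be a function on $\K$. Corollary \ref{cor: additive}, applied with $\xi=\vartheta=0$ to the components of $f=\sum_k\mu(k)g(k)\zeta_k$, gives
\begin{align}\label{eq: drift}
 \E\Big|\int_{t_1}^{t_2}\sum_k\mu(k)g(k)\zeta_k(r)\,\dd r\Big|^2\lesssim\tau\int|\mu(k)|^2\jb k^{-2s}m(\dd k).
\end{align}
We use this for the modes with $|k|>\Lambda=\tau^{-1/(2s)}$, and stationarity for the remaining ones. For $Y^\e=X^\e-Z$, we find
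\begin{align}\label{eq: tight}
 \E|Y^\e_{t_2}-Y^\e_{t_1}|^2\lesssim\tau\Lambda^{\gamma-2s}+\tau^2\Lambda^\gamma\lesssim\tau^{2-\frac\gamma{2s}} .
\end{align}
Corollary \ref{cor: additive} with $f=1$ and $\xi=\vartheta=k$ proves \eqref{eq: occupation} for $X^\e$. Next, define
\[
 R^{\e,\delta}_t=Y^\e_t+\int_0^t\Big((\varrho_\delta\ast\eta^\e)(X^\e_r)+\int_0^r\nabla(\varrho_\delta\ast V^\e)(X^\e_r-X^\e_u)\,\dd u\Big)\dd r .
\]
Then \eqref{eq: drift} with $\mu(k)=\widehat\varrho(\delta k)-1$ shows that
\begin{align}\label{eq: remainder}
 \E|R_t^{\e,\delta}|^2\leq C_t\int|1-\widehat\varrho(\delta k)|^2\jb k^{-2s}m(\dd k)\leq C_{t,\varrho}\,\delta^{2\kappa}.
\end{align}
By Section \ref{sec: modes}, the bounds \eqref{eq: occupation}, \eqref{eq: tight} and $\E|R_t^{\e,\delta}|^2\leq C_{t,\varrho}\delta^{2\kappa}$ hold for $X^\e$ and general $m$.

\textit{Step 2.} The exponent in \eqref{eq: tight} exceeds one, so $(Y^\e,Z)$ is tight by Kolmogorov's criterion. For two mollifiers $\rho,\rho'$, we have $[\widehat\rho(\e\,\cdot)-\widehat{\rho'}(\e'\cdot)]\lesssim(\e\vee\e')^\kappa$. The vector $\E[\cU_{0,T}1]$ is the characteristic functional of $(Y^\e,Z)$ conditional on the initial profile. By Proposition \ref{prop: comparison} and Section \ref{sec: modes}, the conditional characteristic functionals belonging to $(\rho,\e)$ and $(\rho',\e')$ differ by $O((\e\vee\e')^{\kappa/2})$ in $L^2$. Lemma \ref{lemma: criterion} gives convergence to a limit $Q_\eta$, and the same estimate shows that it does not depend on $\rho$.

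\textit{Step 3.} Assertion (a) holds for $X^\e$, because $X^\e|_{[0,t]}$ is a function of $\eta$ and $Z|_{[0,t]}$. The law of $(\eta,Z)$ does not depend on $\e$. Hence the convergence extends to products of a bounded continuous function of $X^\e$ and a bounded measurable function of $(\eta,Z)$, and (a) passes to the limit. For fixed $\delta$, the fields $\varrho_\delta\ast\eta^\e$ and $\nabla(\varrho_\delta\ast V^\e)$ converge locally uniformly as $\e\to0$. Thus $R_t^{\e,\delta}$ converges in law to the corresponding expression for $(X,Z,\eta)$. Now (b) follows from \eqref{eq: remainder} and Fatou's lemma. Finally, \eqref{eq: occupation} passes to the limit, and integration over $k$ gives the Sobolev regularity in (c).
\end{proof}

\subsection{Divergence}

For $H\gamma\geq1$, the force accumulated at small scales acts like a Brownian motion with diverging variance. We detect this by expanding the propagator to second order and bounding the remainder with Theorem \ref{thm: energy}.

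\begin{proof}[Proof of Theorem \ref{thm: divergence}]
Let $\sigma(k)=\widehat\rho(\e k)$ and
\[
 D_\e=\sum_{j\geq0:\ 2^j\leq1/\e}2^{j(\gamma-1/H)},
\]
so that $D_\e\to\infty$. Condition (B1) gives $\int\sigma^2\,\dd m\lesssim\e^{-\gamma}$. Using this bound for $|p+k|>1/\e$, and dyadic shells otherwise, we obtain
\begin{align}\label{eq: D}
 \sup_p\int\sigma(k)^2\jb{p+k}^{-1/H}m(\dd k)\lesssim D_\e .
\end{align}
In Steps 1 to 3, the measure $m$ is finitely supported and satisfies (B1). We take $T=1$, $\vartheta=0$ and a constant $\xi\in\R^d$, and put $\Phi_t=\cU_{t,1}1$ and $\phi_t=(1,\Phi_t)$.

\textit{Step 1.} Let $f=A1=\sum_k(\xi\cdot g(k))\zeta_k$ and $G_t=\int_0^t\ee^{-\ii(z_t-z_r)\cdot P}f\,\dd r$. Both belong to the first chaos. For a $C^1$ path $z$, we apply \eqref{eq: weak} with $w_t=1$ and with $w_t=G_t$. Since $G_0=0$ and $(G_1,\Phi_1)=0$, we get
\[
 1-\phi_0=\ii\int_0^1(f,\Phi_t)\,\dd t,\qquad 0=\int_0^1(f-\ii AG_t,\Phi_t)\,\dd t .
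\]
Hence $1-\phi_0=\int_0^1(AG_t,\Phi_t)\,\dd t$, that is,
\begin{align}\label{eq: second order}
 1-\phi_0=\int_0^1q_t\phi_t\,\dd t+\int_0^1\big(a^*(g)\cdot(P+\xi)G_t,\Phi_t\big)\,\dd t,
\end{align}
with the real number
\[
 q_t=\int_0^t\sum_k|\xi\cdot g(k)|^2\ee^{-\ii k\cdot(z_t-z_r)}\,\dd r .
\]
By approximation, \eqref{eq: second order} also holds for $z=B^H$.

\textit{Step 2.} A Gaussian computation gives
\begin{align}\label{eq: q mean}
 \int_0^1\E q_t\,\dd t\geq c\sum_k|\xi\cdot g(k)|^2\jb k^{-1/H}.
\end{align}
Since $H<1/2$, two adjacent increments of a fractional Brownian motion have correlation at most $1/2$ in modulus. For $r<r'<t$, the variance of $k\cdot(B^H_t-B^H_r)+l\cdot(B^H_t-B^H_{r'})$ is therefore at least
\[
 \tfrac12\big(|k|^2(r'-r)^{2H}+|k+l|^2(t-r')^{2H}\big).
\]
Integrating over $r,r'$ and using \eqref{eq: D} twice, we find
\begin{align}\label{eq: q square}
 \E q_t^2\lesssim|\xi|^4\sum_{k,l}|g(k)|^2|g(l)|^2\jb k^{-1/H}\jb{k+l}^{-1/H}\lesssim|\xi|^4D_\e^2 .
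\end{align}

\textit{Step 3.} We show that the last term in \eqref{eq: second order} has expectation $o(D_\e)$ for fixed $\xi$, uniformly in $m$. Let $\overline G_t=\E[G_t|\cS_t]$, and let $u_t^{(2)}$ be the component of $\E[\Phi_t|\cS_t]$ in the second chaos. By (N2), this expectation is bounded in modulus by $I_1I_2$, where
\[
 I_1^2=\int_0^1\E\|(P+\xi)\overline G_t\|^2\,\dd t,\qquad I_2^2=\int_0^1\E\|a(g)u_t^{(2)}\|^2\,\dd t .
\]
By (N3),
\[
 I_1^2\leq C_\xi\int\sigma(k)^2\jb k^{2-2/H}m(\dd k).
\]
If $v$ lies in the second chaos and is supported on $\{|P|<2^{j+1}\}$, then \eqref{eq: annihilation} and (B1) give $\|a(g)v\|^2\lesssim\min\{2^j,\e^{-1}\}^\gamma\|v\|^2$. With $\beta_j$ as in Theorem \ref{thm: energy}, it follows that
\[
 I_2\lesssim1+\sum_{j\geq0}\min\{2^j,\e^{-1}\}^{\gamma/2}\,2^{-\frac j{2H}}\beta_j .
\]

Suppose that $H\gamma>1$. The first bound in \eqref{eq: shells} gives $I_2\lesssim D_\e^{1/2}$. For every $R\geq1$, \eqref{eq: D} gives $I_1^2\leq C_\xi(R^\gamma+R^{2-1/H}D_\e)$. Since $H<1/2$, this means $I_1=o(D_\e^{1/2})$.

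Suppose that $H\gamma=1$. Then $D_\e$ is of order $\log(1/\e)$, and the two bounds in \eqref{eq: shells} give $I_2=o(D_\e)$. Moreover $\gamma>2$, so that $2/H-2>\gamma$ and $I_1\leq C_\xi$. In both cases, $I_1I_2=o(D_\e)$.

\textit{Step 4.} The increments of $B^H$ are stationary, so $\|1-\phi_t\|_{L^2}\leq\|1-\ee^{\ii\xi\cdot Y^\e_{1-t}}\|_{L^2}$. Take expectations in \eqref{eq: second order}, write $\phi_t=1-(1-\phi_t)$, and sum over $\xi=\lambda e_1,\dots,\lambda e_d$ with $\lambda>0$. By \eqref{eq: q mean}, \eqref{eq: q square} and Step 3,
\[
 \frac1{D_\e}\int\sigma(k)^2\jb k^{-1/H}m(\dd k)\leq C\sum_{i=1}^d\int_0^1\big\|1-\ee^{\ii\lambda e_i\cdot Y^\e_t}\big\|_{L^2}\,\dd t+o_\lambda(1).
\]
Here $C$ does not depend on $\lambda$, and $o_\lambda(1)\to0$ as $\e\to0$, uniformly in $m$. By Section \ref{sec: modes}, this inequality holds for general $m$. Since $\sigma\geq1/2$ on $\{|k|\leq c_\rho/\e\}$, condition (B2) gives, for small $\e$,
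\[
 \int\sigma(k)^2\jb k^{-1/H}m(\dd k)\gtrsim\sum_{j\geq0:\ 2^j\leq c_\rho/\e}2^{-j/H}m(\{|k|\leq2^j\})\gtrsim D_\e .
\]
Thus there is $c>0$ such that, for every $\lambda>0$,
\[
 \liminf_{\e\to0}\sum_{i=1}^d\int_0^1\big\|1-\ee^{\ii\lambda e_i\cdot Y^\e_t}\big\|_{L^2}\,\dd t\geq c .
\]
If $(X_t^{\e_n})_n$ were tight for almost every $t$, then $\sup_n\|1-\ee^{\ii\lambda e_i\cdot Y^{\e_n}_t}\|_{L^2}$ would tend to zero as $\lambda\to0$ for almost every $t$. By dominated convergence, this contradicts the last display.
\end{proof}

\subsection{Examples}

In the first two examples, $Z=B^H$ and $H<1/2$.

\begin{Example}[Dirac interaction]
Let $V=\beta\delta_0$ with $\beta>0$. The mollified polymers converge if and only if $Hd<1$. In this case, the limit has a square integrable local time $L$ and solves
\[
 X_t=B^H_t-\int_0^t(\eta+\beta\nabla L_r)(X_r)\,\dd r
\]
in the sense of Theorem \ref{thm: convergence}.(b).
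\end{Example}
\begin{proof}
Here $m(\dd k)=\beta(2\pi)^{-d}\dd k$, which satisfies (B1) and (B2) with $\gamma=d$. If $Hd<1$, then $\frac1{2H}-\frac d2>0$, and the local time exists by Theorem \ref{thm: convergence}.(c).
\end{proof}

\begin{Example}[Riesz interaction]
Let $0<\gamma<d$ and $V(x)=\beta|x|^{-\gamma}\varphi(x)$ with $\beta>0$. Here either $\varphi\equiv1$, or $\varphi$ is even, smooth, compactly supported and positive definite with $\varphi(0)=1$. The mollified polymers converge if and only if $H\gamma<1$.
\end{Example}
\begin{proof}
The measure $m$ is the convolution of $c|k|^{\gamma-d}\dd k$ with a symmetric probability measure. The first factor satisfies (B1) and (B2), and both conditions are preserved by the convolution.
\end{proof}

\begin{Remark}
The path $\psi$ in Section \ref{sec: noise} is arbitrary and does not enter the constants. By conditioning, Theorem \ref{thm: convergence} therefore remains valid when any continuous process independent of $(B^H,\eta)$ is added to the noise. This includes independent Volterra It\^o processes as in \cite{F} with continuous paths.
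\end{Remark}

\section{Stochastic equations with divergence-free drift}

Let $\T^d=(\R/2\pi\mathbb Z)^d$, and let $\mathcal C^{-\alpha}=B^{-\alpha}_{\infty,\infty}(\T^d;\R^d)$. For $b\in\mathcal C^{-\alpha}$ and $x\in[0,2\pi)^d$, let $b^\e=\rho_\e\ast b$ and consider
\[
 X^{\e,x}_t=x+\int_0^tb^\e(X_r^{\e,x})\,\dd r+Z_t .
\]

\begin{Theorem}\label{thm: divfree}
Let $H<1/2$ and $0\leq\alpha<\frac1{2H}$, and let $b\in\mathcal C^{-\alpha}$ be divergence-free. There is a measurable family $(Q_x)$, independent of the mollifier, such that the law of $(X^{\e,x},Z)$ converges weakly to $Q_x$, in Lebesgue measure as a function of $x$. If $x$ is uniformly distributed and $(X,Z)$ has conditional law $Q_x$, then
\[
 X_t=x+\lim_{\delta\to0}\int_0^tb^\delta(X_r)\,\dd r+Z_t\qquad\text{in }L^2 .
\]
\end{Theorem}
\begin{proof}
Take $\cH=L^2(\T^d)$ and $P=-\ii\nabla$. Define $\cU_{t,r}$ as in Section \ref{sec: modes}, with the position on the torus in place of $\zeta$ and with $Y=\int b^\e(X_r)\,\dd r$. These operators are unitary because $\operatorname{div}b^\e=0$, and their generator is $\ii\dot z\cdot(P+\vartheta)+b^\e\cdot(\nabla+\ii\xi)$. Lemma \ref{lemma: flow} holds for smooth $f$ with the same proof, where time reversal now replaces $b^\e$ by $-b^\e$.

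Choose $\alpha<\alpha'<s<\frac1{2H}$ with $s>1$. We claim that every smooth divergence-free field $v$ satisfies
\begin{align}\label{eq: product}
 \big|\big(f_1,v\cdot(\nabla+\ii\xi)f_2\big)\big|\lesssim\jb\xi\,\|v\|_{\mathcal C^{-\alpha'}}\|f_1\|_s\|f_2\|_s .
\end{align}
Consider the $j$-th Littlewood--Paley block of $v$, and split $f_1,f_2$ into frequencies below and above $2^{j-3}$. The low blocks of $v$ are bounded directly. For the other blocks, the term in which both $f_1$ and $f_2$ have low frequency vanishes. The term in which $f_1$ has high frequency is at most
\[
 C\jb\xi\,2^{j(\alpha'-s)}\|v\|_{\mathcal C^{-\alpha'}}\|f_1\|_s\|f_2\|_1 .
\]
In the remaining term, $f_2$ has high frequency. As the block is divergence-free, we may move the derivative onto $f_1$ and obtain the same bound with $f_1,f_2$ exchanged. Summation over $j$ proves \eqref{eq: product}.

For two mollified drifts $b^\e$ and $b'^{\e'}$, the analogue of \eqref{eq: duality} without cutoff reads
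\[
 (f,\cU_{0,T}1-\cU'_{0,T}1)=\int_0^T\big(\Psi_t,(b^\e-b'^{\e'})\cdot(\nabla+\ii\xi_t)\Phi'_t\big)\,\dd t .
\]
By (N2), \eqref{eq: product} and \eqref{eq: two sided}, we obtain
\[
 \big\|\E[\cU_{0,T}1]-\E[\cU'_{0,T}1]\big\|\lesssim\|b^\e-b'^{\e'}\|_{\mathcal C^{-\alpha'}}\longrightarrow0 .
\]
For uniformly distributed $x$, we split $b^\e$ at the frequency $\tau^{-1/(2s)}$ and use Corollary \ref{cor: additive} as in \eqref{eq: tight}. This gives $\E|Y^\e_{t+\tau}-Y^\e_t|^2\lesssim\tau^{2-\alpha'/s}$, and hence tightness. Lemma \ref{lemma: criterion} now yields the convergence. Finally, Corollary \ref{cor: additive} shows that
\[
 \E\Big|Y_t^\e-\int_0^tb^\delta(X^{\e,x}_r)\,\dd r\Big|^2\leq C_t\|b^\e-b^\delta\|_{-s}^2 .
\]
Letting first $\e\to0$ and then $\delta\to0$ proves the equation.
\end{proof}

\begin{Remark}
For $d\geq2$ and $Z=B^H$, the conclusion fails at $\alpha=\frac1{2H}$. Take the shear flow $b(x)=e_1\sum_{j\geq0}2^{j/(2H)}\cos(2^jx_2)$, which belongs to $\mathcal C^{-1/(2H)}$. Then $\int_0^1b^\delta(X_r)\,\dd r=\int_0^1b^\delta(x+B^H_r)\,\dd r$. For uniformly distributed $x$, its second moment is comparable to $\|b^\delta\|^2_{-1/(2H)}$, which diverges as $\delta\to0$.
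\end{Remark}

\end{document}
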